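\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ot}{\otimes}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
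\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Mat}{\mathrm{Mat}}

\title[Interpolations and the eighth moment]{Interpolations of representation categories and the eighth moment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which families of group representations in characteristic zero can be interpolated by a symmetric tensor category. The known criterion asks for a uniform bound on the invariants in every tensor power. We show that one bound is enough: if $G$ is reductive and $\dim\End_G(V^{\ot4})=M$, then $\dim\End_G(V^{\ot n})\le 2^{M^cn^2}$ for all $n$, where $c$ is an absolute constant. The number $4$ cannot be lowered, and the bound is optimal up to the value of $c$. The same inequality holds for actions on semisimple algebras. For commutative algebras it is an explicit form of a theorem of Cherlin and Hrushovski on permutation groups with few orbits on quadruples. We also show that the families that can be interpolated are exactly those assembled from such permutation groups, representations of bounded dimension, natural representations of classical groups, and Weil representations. In the resulting categories the logarithm of the length of $X^{\ot n}$ is zero or grows like $n$, $n\log n$ or $n^2$. The proofs use the classification of finite simple groups.
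\end{abstract}

\maketitle

\section{Introduction}
Deligne \cite{De} showed that the representation categories of the symmetric, general linear and orthogonal groups lie in families $\Rep(S_t)$, $\Rep(\GL_t)$ and $\Rep(\mathrm O_t)$ with a continuous parameter. Many other sequences of groups have been interpolated since; see \cite{Kn} for $\GL_t(\FF_q)$ and wreath products, and \cite{HS} for the other finite classical groups. Meir \cite{Me} placed such constructions in a common framework based on invariant theory. In this paper we determine how far the method reaches.

We first recall the framework. Let $K$ be an algebraically closed field of characteristic zero. Fix a type of algebraic structure, that is, the degrees of a finite list of structure tensors. Let $Con^{a,b}$ be the span of the diagrams with $b$ inputs and $a$ outputs made from these tensors. A character $\chi$ of the ring $Con^{0,0}$ of closed diagrams gives a pairing $Con^{a,b}\ot Con^{b,a}\to K$, whose rank we denote by $\rk^{a,b}(\chi)$. The quotients by the radicals are the hom-spaces of a category $\cC_\chi$. The character is \emph{good} if $\cC_\chi$ is semisimple abelian with finite dimensional hom-spaces. We call it \emph{classical} if it comes from a structure on a finite dimensional vector space; then $\cC_\chi\cong\Rep(G)$ for a reductive group $G$. Reductive groups need not be connected, and in particular they may be finite.

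Meir proved that a polynomial family $(\chi_t)$ with infinitely many classical members is generically good, provided that for \emph{every} $(a,b)$ the rank $\rk^{a,b}$ is bounded on those members. Interpolation by ultraproducts needs the same hypothesis. This leaves two questions. Which families satisfy these infinitely many conditions, and which categories can they produce?

Let a reductive group $G$ act on a non-zero finite dimensional semisimple algebra $A$, and put
$$m_n(A)=m_n(G,A)=\dim (A^{\ot n})^G .$$
If $A=\End(V)$ then $m_n(A)=\dim\End_G(V^{\ot n})$. Over $\CC$ this is the $2n$-th absolute moment of the character of $V$ on a maximal compact subgroup, so $m_4$ is the eighth moment. If $A=K^X$ for a finite set $X$, then $m_n(A)$ is the number of orbits on $X^n$. Our first main result is the following.

\begin{theorem}\label{thm:main1}
There is an absolute constant $c$ such that for all $G$ and $A$ as above and all $n\ge1$,
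$$m_n(A)\le 2^{M^cn^2},\qquad\text{where } M=m_4(A).$$
\end{theorem}

In Section \ref{sec:examples} we will see that $m_3$ does not control $m_4$, and that both the factor $n^2$ and a positive power of $M$ are needed. Theorem \ref{thm:main1} follows from a two-sided estimate, which determines the whole sequence $(m_n)$ up to a rescaling of $n$.

\begin{theorem}\label{thm:main2}
There is an absolute constant $c$ with the following property. Let $d=\dim A\ge2$ and $M=m_4(A)$. Then there are positive integers $L\le M^c$ and $r$ such that the function
$$\Phi(n)=\max\bigl\{\min(n,d)^n,\ 2^{\,n\min(n,r)}\bigr\}$$
satisfies $\Phi(n)\le m_{Ln}(A)$ and $m_n(A)\le\Phi(Ln)$ for all $n\ge1$.
\end{theorem}

We can also describe the representations themselves. For this we take $K=\CC$ and use compact Lie groups. We call a projective representation $\omega$ of such a group a \emph{Weil representation with phase space $U$} if $U$ is a finite elementary abelian group, and the algebra $\End(\omega)$ has a grading $\bigoplus_{u\in U}B_u$ by lines which are permuted by the group.

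\begin{definition}\label{def:standard}
A projective representation $W$ of $H$ is an \emph{atom of complexity at most $L$} if one of the following holds:
\begin{enumerate}
\item[(a)] $\dim W\le L$.
\item[(b)] Modulo scalars, the identity component $H^0$ acts as $\SU(W)$, $\SO(W)$ or $\Sp(W)$.
\item[(c)] $W$ is a summand of a Weil representation of a central extension of $H$, whose phase space $U$ has at most $L$ orbits of quadruples.
\end{enumerate}
A representation $\bigoplus_{x\in X}V_x$ of $G$ is \emph{standard of complexity at most $L$} if $G$ permutes the summands, has at most $L$ orbits on $X^4$, and each $V_x$ is, as a projective representation of $G_x$, a tensor product of at most $L$ atoms of complexity at most $L$.
\end{definition}

\begin{theorem}\label{thm:main3}
For a family $(G_i,V_i)$ of representations of compact Lie groups the following conditions are equivalent:
\begin{enumerate}
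\item For every $n$, the dimension of $\End_{G_i}(V_i^{\ot n})$ is bounded.
\item The dimension of $\End_{G_i}(V_i^{\ot 4})$ is bounded.
\item The $V_i$ are summands of standard representations of bounded complexity.
\end{enumerate}
\end{theorem}

The sets $X$ that occur here are the finite structures with few $4$-types, whose structure theory is the subject of the book of Cherlin and Hrushovski \cite{CH}.

For Meir's families the infinitely many conditions now become one. A \emph{one-parameter family} $(\chi_t)_{t\in K}$ is a family of characters whose value on each closed diagram is a polynomial in $t$.

\begin{theorem}\label{thm:main4}
Assume that $K$ is uncountable, and let $(\chi_t)$ be a one-parameter family with infinitely many classical members. Then $\chi_t$ is good for all but countably many $t$ if and only if $\rk^{4,4}$ is bounded on some infinite set of classical members. If $M$ is such a bound, then $\rk^{n,n}(\chi_t)\le 2^{M^cn^2}$ for all $t$ and $n$.
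\end{theorem}

No polynomiality is needed if one uses ultraproducts. Let $V_i$ be finite dimensional representations over $K$ of arbitrary groups $\Gamma_i$, and let $V=(V_i)$ be the corresponding object in an ultraproduct of the categories $\Rep(\Gamma_i)$. Let $\cC$ be the full subcategory of subquotients of finite direct sums of the objects $V^{\ot a}\ot(V^*)^{\ot b}$. It is linear over an ultrapower of $K$. It is called \emph{pre-Tannakian} if its objects have finite length and its hom-spaces are finite dimensional. We write $\ell$ for length.

\begin{theorem}\label{thm:main5}
The category $\cC$ is pre-Tannakian if and only if $V^{\ot4}$ has finite length. In this case, for every object $X$ of $\cC$ which is neither zero nor invertible, $\log\ell(X^{\ot n})$ has order of magnitude $n$, $n\log n$ or $n^2$ as $n\to\infty$.
\end{theorem}

The three cases correspond to the behaviour of the numbers $d$ and $r$ of Theorem \ref{thm:main2} along the ultrafilter:
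\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
$d$ & $r$ & $\log\ell(X^{\ot n})$ & Examples\\ \hline
bounded & bounded & $n$ & $\Rep(G)$\\ \hline
unbounded & bounded & $n\log n$ & $\Rep(S_t)$, $\Rep(\GL_t)$, $\Rep(\mathrm O_t)$\\ \hline
unbounded & unbounded & $n^2$ & $\Rep(\GL_t(\FF_q))$, $\Rep(\Sp_t(\FF_q))$\\ \hline
\end{tabular}
\end{center}
So the growth $2^{O(n^2)}$ of Knop's categories is the limit of interpolation in characteristic zero. In particular, Snowden's categories of doubly exponential growth \cite{Sn} have no faithful exact monoidal functor to any pre-Tannakian category obtained in this way. We do not treat limits of modular representations or of representations of supergroups.

Two earlier theories are closest to ours, and both rest on the classification of finite simple groups. Cherlin and Hrushovski \cite{CH}, building on the primitive case \cite{KLM,Ma}, proved that for finite permutation groups a bound on $m_4$ gives a bound on every $m_n$; see also the account in \cite{Wo}. This is the commutative case of Theorem \ref{thm:main1} without the explicit dependence on $M$. Our proof does not use their theorem. On the linear side, Larsen's alternative \cite{Ka} and the theorem of Guralnick and Tiep \cite{GT} describe the subgroups of a classical group whose low moments \emph{equal} those of the ambient group. Theorem \ref{thm:main3} allows any bound on the eighth moment, at the price of a less precise list.

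The moments $m_n$ are integrals of powers of a non-negative function. In Section \ref{sec:reduction} we combine this with the usual Clifford-theoretic decomposition to reduce to algebras without stable subalgebras. H\"older's inequality and Kraft's inequality for trees make it unnecessary to understand how the different pieces interact. Sections \ref{sec:linear} and \ref{sec:simple} treat the pieces, according to whether a minimal normal subgroup is abelian or not. Theorem \ref{thm:main3} is proved in Section \ref{sec:standard}, and Theorems \ref{thm:main4} and \ref{thm:main5} in Section \ref{sec:interpolations}.

\section{Preliminaries and notations}
\subsection{Moments}
The data in Theorems \ref{thm:main1} and \ref{thm:main2} are defined over a countable algebraically closed field, so we may take $K=\CC$. Replacing $G$ by a maximal compact subgroup does not change the invariants. Since the maximal compact subgroups of $\Aut(A)$ are conjugate, $A$ then has an invariant $C^*$-structure.

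Until Section \ref{sec:interpolations}, $G$ is therefore a compact Lie group. A \emph{$G$-algebra} is a non-zero finite dimensional $C^*$-algebra on which $G$ acts by $*$-automorphisms, and its \emph{subalgebras} are unital and closed under $*$. For any representation $Y$ we write $\theta_Y$ for the character and put $m_n(Y)=\dim(Y^{\ot n})^G=\int_G\theta_Y^n$. All Haar measures have mass one. For a finite $G$-set $X$ we write $m_n(X)=m_n(\CC^X)$, also when $X$ is a finite vector space. The numbers $m_n$ do not increase on passing to a subrepresentation or a quotient.

If $A$ is a $G$-algebra then $\theta_A\ge0$. Indeed, only the simple factors fixed by $g$ contribute to $\theta_A(g)$. On such a factor $g$ acts as conjugation by a unitary $u$, with trace $|\Tr u|^2$.

\begin{lemma}\label{lem:basic}
Let $A,A_1,\ldots,A_k$ be $G$-algebras, and let $H\le G$ be a closed subgroup.
\begin{enumerate}
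\item We have $m_a(A)m_b(A)\le m_{a+b}(A)$, the sequence $m_n(A)$ is non-decreasing, and $\ell(A)\le m_2(A)$. If $\dim A\ge2$ then $2^n\le m_{2n}(A)$.
\item $m_n(A_1\ot\cdots\ot A_k)\le\max_i m_{kn}(A_i)$ and $m_n(A_1\oplus\cdots\oplus A_k)\le k^n\max_im_n(A_i)$.
\item $m_n(G,A)\le m_n(H,A)$. If $H$ has finite index, then
$$m_n(H,A)\le[G:H]\,m_n(G,A)\quad\text{and}\quad m_n(H,A)^2\le m_2(G,G/H)\,m_{2n}(G,A).$$
\item If $H$ has finite index and $B$ is an $H$-algebra, then $m_n(H,B)\le m_n(G,\Ind_H^GB)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), tensor products of invariants are invariant, $1\in A$ is invariant, and $m_2(A)=\dim\End_G(A)$ because $A$ is self-dual. Part (2) consists of the inequalities of H\"older and Minkowski. In (3) the first claim is clear and the second follows from $\theta_A\ge0$. The third is the Cauchy--Schwarz inequality applied to $\int_H\theta_A^n=\int_G\theta_A^n\theta_{G/H}$. For (4), $\Ind_H^G(B^{\ot n})$ is a summand of $(\Ind_H^GB)^{\ot n}$.
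\end{proof}

The next observation is a version of the classical argument of Burnside and Brauer on powers of a faithful character.

\begin{lemma}\label{lem:generation}
Let $A$ be a $G$-algebra with $\ell(A)\le M$, and let $Y\subseteq A$ be a stable subspace containing $1$. Then the algebra generated by $Y$ is $Y^M$.
\end{lemma}
\begin{proof}
The chain of subrepresentations $Y\subseteq Y^2\subseteq\cdots$ is constant from its first repetition on.
\end{proof}

For $r\ge1$ we put
$$\gamma_r(n)=2^{\,n\min(n,r)},\qquad \Psi_r(n)=\max\{n^n,\gamma_r(n)\}.$$
Since $\frac1n\log\Psi_r(n)$ is non-decreasing, we have
\begin{equation}\label{eq:psi}
2^n\le\Psi_r(n)\le 2^{n^2},\qquad \Psi_r(a)\Psi_r(b)\le\Psi_r(a+b).
\end{equation}

\begin{lemma}\label{lem:lower}
Let $G$ act by automorphisms on a finite group, and let $\Delta$ be a stable subset that contains a subgroup isomorphic to $\FF_p^r$. Then $\gamma_r(n)\le m_{2n}(\Delta)$.
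\end{lemma}
\begin{proof}
A $2n$-tuple in the subgroup defines a homomorphism on $\FF_p^{2n}$, whose kernel depends only on the orbit of the tuple. Every subspace of codimension $j=\min(n,r)$ occurs as a kernel, and there are at least $p^{j(2n-j)}\ge2^{nj}$ such subspaces.
\end{proof}

\subsection{Finite classical groups}
We refer to \cite{GLS} and \cite{KL} for the automorphisms, covering groups and root subgroups of the finite simple groups. Let $U$ be a vector space of dimension $e\ge9$ over a finite field. A \emph{classical group on $U$} is one of the quasisimple groups $\SL(U)$, $\SU(U)$, $\Sp(U)$, $\Omega(U)$, the forms being non-degenerate.

\begin{lemma}\label{lem:witt}
If $\Sigma$ is a classical group on a vector space $U$ over $\FF_Q$, then $m_n(\Sigma,U\times U^*)\le Q^{10n^2}$.
\end{lemma}
\begin{proof}
Suppose that there is a form. Then $U^*\cong U$ as $\Sigma$-sets. By Witt's theorem, the orbit of a linear map $\FF_Q^{2n}\to U$ under the full isometry group is determined by its kernel and by the pull-back of the form. Each of these has at most $Q^{4n^2}$ values, and $\Sigma$ has index at most $Q^2$. For $\GL(U)$, the orbit of $n$ vectors and $n$ covectors is determined by the linear relations among the vectors, those among the covectors, and the pairings. This gives at most $Q^{3n^2+1}$ orbits of $\SL(U)$.
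\end{proof}

We need the following consequence of the theorems of Aschbacher and Liebeck.

\begin{theorem}\label{thm:AL}
There is an absolute constant $e_0\ge9$ such that if $e\ge e_0$ and $H\le\Gamma\mathrm L_e(q)$ contains the scalars, then one of the following holds:
\begin{enumerate}
\item[(a)] $H$ is reducible or imprimitive on $\FF_q^e$.
\item[(b)] $H$ normalizes a unital subring of $\Mat_e(\FF_q)$ isomorphic to $\Mat_{e/a}(\FF_{q^a})$ with $a>1$, to $\Mat_{e'}(\FF_q)$ with $\sqrt e\le e'<e$, or to $\Mat_e(\FF_{q_0})$ with $q_0<q$.
\item[(c)] $H\le\FF_q^\times\cdot\Sym_b$ with $b\in\{e+1,e+2\}$, acting on the fully deleted permutation module.
\item[(d)] $|H|\le q^{5e/2}$.
\item[(e)] $H$ contains a classical group on $\FF_q^e$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\Sigma$ be minimal among the classical groups normalized by $H$. If (e) fails, then $H$ lies in a maximal subgroup $H_1$ of $H\Sigma$ that does not contain $\Sigma$. By \cite{As} (see \cite[Theorem 1.2.1]{KL}), $H_1$ belongs to one of the classes $\cC_1,\ldots,\cC_8,\mathcal S$. The class $\cC_8$ is excluded by the choice of $\Sigma$. The classes $\cC_1,\cC_2$ give (a), and $\cC_3,\cC_4,\cC_5$ give (b). In $\cC_6$ we have $|H_1|\le q^2e^{2+4\log_2e}$. In $\cC_7$ we have $e=a^j$ with $j\ge2$ and $|H_1|\le j!\,q^{ja^2+1}$. Both give (d) for large $e$.

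In the class $\mathcal S$, \cite[Theorem 4.2]{Li} leaves three possibilities when $e>56$: case (c) holds; or $H_1$ has order less than $q^{2e+4}$ modulo scalars; or its socle modulo scalars is $\mathrm{PSL}_b(q)$ and $e=\binom b2$. In the last two cases $|H_1|\le q^{2e+O(\sqrt e)}$, which gives (d).
\end{proof}

\section{Reduction to basic algebras}\label{sec:reduction}
A $G$-algebra $B$ is called \emph{basic} if $\dim B\ge2$ and its only stable subalgebras are $\CC$ and $B$. The centre is a stable subalgebra. So a basic algebra is either a matrix algebra, or $\CC^X$ for a primitive $G$-set $X$. We show in this section that the moments of any $G$-algebra are controlled by those of basic ones. The classification of finite simple groups is not used here.

\begin{lemma}\label{lem:diagonal}
Let $A$ be a $G$-algebra, and let $1=\sum_{x\in X}\epsilon_x$ be a sum of non-zero orthogonal projections which are permuted by $G$, each lying in a single simple factor of $A$. Put $D=\bigoplus_x\epsilon_xA\epsilon_x$. Then $m_n(A)\le m_{2n}(D)$.
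\end{lemma}
\begin{proof}
We have $A=\bigoplus_{x,y}\epsilon_xA\epsilon_y$. A summand contributes to $\theta_A(g)$ only if $g$ fixes $x$ and $y$, and $\epsilon_x,\epsilon_y$ lie in the same simple factor. If $g$ acts on that factor by the unitary $u$, the contribution is $a_x\overline{a_y}$, where $a_x=\Tr(u\epsilon_x)$. Summing over the fixed points of $g$, we get
$$\theta_A(g)\le\Bigl(\sum_x|a_x|\Bigr)^2\le\theta_X(g)\sum_x|a_x|^2=\theta_X(g)\theta_D(g).$$
Hence $m_n(A)^2\le m_{2n}(X)m_{2n}(D)$. Finally, $\CC^X\subseteq D$.
\end{proof}

The next lemma treats a whole chain of subgroups at once. Applying H\"older's inequality at each step separately would lose a factor exponential in the length of the chain.

\begin{lemma}\label{lem:tree}
Let $G=G_0\ge G_1\ge\cdots\ge G_s=H$ be closed subgroups of finite index, put $X_i=G_{i-1}/G_i$, and let $B$ be an $H$-algebra. Then
$$m_n(G,\Ind_H^GB)\le m_2(G,G/H)\cdot\max\bigl\{m_{2n}(H,B),\ \max_i m_{4sn}(G_{i-1},X_i)\bigr\}.$$
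\end{lemma}
\begin{proof}
We may assume that $s\ge1$. Write $D=\Ind_H^GB=\bigoplus_{x\in G/H}B_x$. The sets $G/G_i$ are the levels of a rooted tree on which $G$ acts. Fix $g\in G$. For a leaf $x$ fixed by $g$, let $\pi_x$ be the product, over the proper ancestors $v$ of $x$, of the number of children of $v$ fixed by $g$.

Walk down from the root, choosing a fixed child uniformly at random as long as there is one. The walk reaches $x$ with probability $1/\pi_x$. So $\sum_x1/\pi_x\le1$, where $x$ runs over the fixed leaves; this is Kraft's inequality. By convexity,
$$\theta_D(g)^n=\Bigl(\sum_x\frac1{\pi_x}\cdot\pi_x\theta_{B_x}(g)\Bigr)^n\le\sum_x\pi_x^{n-1}\theta_{B_x}(g)^n\le\sum_x\pi_x^{n}\theta_{B_x}(g)^n .$$
As a function of $g$, the last sum is induced from the class function $(\theta_{X_1}\cdots\theta_{X_s}\theta_B)^n$ on $H$. We integrate, and use H\"older's inequality with exponents $2s,\ldots,2s,2$:
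$$m_n(G,D)\le\int_H(\theta_{X_1}\cdots\theta_{X_s}\theta_B)^n\le\max\bigl\{m_{2n}(H,B),\ \max_im_{2sn}(H,X_i)\bigr\}.$$
By Lemma \ref{lem:basic}(3), $m_{2sn}(H,X_i)\le|H\backslash G_{i-1}/H|\cdot m_{4sn}(G_{i-1},X_i)$. The number of double cosets is at most $m_2(G,G/H)$.
\end{proof}

\begin{proposition}\label{prop:reduction}
Let $A$ be a $G$-algebra with $m_4(A)\le M$.
\begin{enumerate}
\item There are projections $(\epsilon_x)_{x\in X}$ as in Lemma \ref{lem:diagonal} such that $m_4(X)\le M$, and each $\epsilon_xA\epsilon_x$ is a tensor product of at most $M$ basic matrix $G_x$-algebras with $m_4\le M$.
\item There are finitely many closed subgroups $H_j\le G$ and basic $H_j$-algebras $B_j$ such that for all $n$,
$$\max_jm_n(H_j,B_j)\le m_n(G,A)\le M^{3n}\max_jm_{8Mn}(H_j,B_j).$$
An empty maximum is read as $1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose a maximal stable commutative subalgebra $\CC^X\subseteq A$, with minimal projections $\epsilon_x$. It contains the centre of $A$, so each $B=\epsilon_xA\epsilon_x$ is a matrix algebra. By Lemma \ref{lem:basic}(4), $m_n(G_x,B)\le m_n(G,A)$.

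The only $G_x$-stable commutative subalgebra of $B$ is $\CC\epsilon_x$, since the translates of any other would enlarge $\CC^X$. Every stable subalgebra of $B$ therefore has trivial centre. It is a matrix algebra, and $B$ is its tensor product with its commutant. Splitting off minimal non-trivial stable subalgebras one at a time, we write $B$ as a tensor product of basic algebras. There are at most $\ell(B)\le M$ factors. This proves (1).

For (2), pick one point $x$ in each of the at most $M$ orbits on $X$, and a chain $G=G_0>\cdots>G_s=G_x$ in which each group is maximal in the previous one. The algebras $\CC^{G/G_i}$ form a strictly increasing chain of subrepresentations of $A$. So $s\le M$, and $m_n(G_{i-1},G_{i-1}/G_i)\le m_n(G,A)$ by Lemma \ref{lem:basic}(4). Let the $B_j$ be all the algebras $\CC^{G_{i-1}/G_i}$ and all the tensor factors from (1). The first inequality is then proved. Lemmas \ref{lem:diagonal}, \ref{lem:basic}(2) and \ref{lem:tree} give
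\begin{align*}
m_n(A)&\le M^{2n}\max_xm_{2n}\bigl(\Ind_{G_x}^G\epsilon_xA\epsilon_x\bigr)\\
&\le M^{2n+1}\max_{x,i}\bigl\{m_{4n}(G_x,\epsilon_xA\epsilon_x),\ m_{8Mn}(G_{i-1},G_{i-1}/G_i)\bigr\}.
\end{align*}
It remains to apply Lemma \ref{lem:basic}(2) to the tensor products $\epsilon_xA\epsilon_x$.
\end{proof}

\section{Linear groups with few orbits on triples}\label{sec:linear}
In this section and the next, $M\ge2$ is an integer. The letter $L$ denotes a positive integer bounded by a power of $M$ with an absolute exponent. Its value may change from one occurrence to the next.

\begin{proposition}\label{prop:linear}
Let $H$ act irreducibly on $U=\FF_p^r$, with $m_3(H,U)\le M$. Then
$$\gamma_r(n)\le m_{2n}(H,U)\qquad\text{and}\qquad m_n(H,U)\le\gamma_r(Ln).$$
\end{proposition}
\begin{proof}
We may assume that $H\le\GL(U)$. The first inequality is Lemma \ref{lem:lower}. For $u\neq0$ the pairs $(u,\lambda u)$, $\lambda\in\FF_p$, lie in different orbits. So $p\le M$ and $m_n(H,U)\le M^{rn}$. It is therefore enough to prove that
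\begin{equation}\label{eq:linear}
m_n(H,U)\le2^{Ln^2}.
\end{equation}

\emph{Step 1: reduction to primitive groups.} Let $U=U_1\oplus\cdots\oplus U_k$ be a decomposition into non-zero subspaces permuted by $H$, with $k$ maximal. The number of non-zero components of a vector is invariant, so $k<M$. The group $H$ permutes the summands transitively. The stabilizer $H_1$ of $U_1$ is irreducible and primitive on $U_1$, and $m_3(H_1,U_1)\le M$. If $H'$ is the kernel of the action on the set of summands, then Lemma \ref{lem:basic} gives
$$m_n(H,U)\le m_n(H',U)\le m_{kn}(H',U_1)\le k!\,m_{kn}(H_1,U_1).$$
We may thus assume that $H$ is primitive. Because $m_n\le M^{rn}$, we may also assume that $r>4e_0M^4$.

\emph{Step 2: simple subrings.} Let $E\subseteq\End_{\FF_p}(U)$ be a simple unital subring normalized by $H$. Write $E=\End_F(U_0)$, where $F=\FF_q$, $q=p^f$ and $\dim_FU_0=e$. We call $e$ the degree of $E$. Then $U=U_0\ot_FU'$ for a space $U'$ of some dimension $k$. By the Skolem--Noether theorem each $h\in H$ has the form $h_0\ot h'$, where $h_0$ and $h'$ are semilinear for the same automorphism of $F$. We claim that
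\begin{equation}\label{eq:subring}
\min(e,k)<M,\qquad f\le M,\qquad q\le M^2.
\end{equation}
The first bound holds because $H$ preserves the rank of a tensor. If $u\ne0$, the pairs $(u,\lambda u)$ and $(u,\lambda'u)$ can lie in one orbit only when $\lambda,\lambda'\in F$ are Galois conjugate. So $M\ge q/f\ge2^f/f>f-1$, which gives the other two bounds.

Now choose $E$ minimal among the subrings of this kind which have degree at least $M$. The ring $\End_{\FF_p}(U)$ is one of them. By \eqref{eq:subring} we have $k<M$, and so
$$e=r/(kf)>4e_0M^2.$$
Let $H_0\le\Gamma\mathrm L(U_0)$ be the group of all maps $h_0$ that occur. It contains $F^\times$. Fix $0\ne w\in U'$. If two triples in $U_0\ot w$ are conjugate under $H$, then the corresponding triples in $U_0$ are conjugate under $H_0$. Hence $m_3(H_0,U_0)\le M$.

\emph{Step 3: $H_0$ contains a classical group.} We go through Theorem \ref{thm:AL}. In case (a), tensoring with $U'$ shows that $H$ is reducible or imprimitive. In case (b) we obtain a proper simple subring of $E$ normalized by $H$. Its degree is at least $M$, where for $\Mat_{e/a}(\FF_{q^a})$ we use that $a\le M$ by \eqref{eq:subring}. This contradicts the choice of $E$.

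In case (c), consider the vectors $(1,-1,\ldots,1,-1,0,\ldots,0)\in F^b$ with $2j$ non-zero entries, for $0\le j\le b/4$. The largest multiplicity of an entry is $b-2j$. This number is unchanged by permuting, by scaling, and by adding a constant vector. So $M>b/4$, which is false. In case (d) we get $q^{3e}\le Mq^{5e/2}$, which is false too. Hence $H_0$ contains a classical group $\Sigma$ on $U_0$.

\emph{Step 4: conclusion.} Let $H''$ be the subgroup of $H$ that centralizes $\End_F(U')$. Its index is at most $fq^{k^2-1}$. It lies in $E$, so it is also a subgroup of $H_0$, of index at most $fq^{k^2}$. As an $H''$-set, $U$ is $U_0^k$. Therefore
$$m_n(H,U)\le m_{kn}(H'',U_0)\le fq^{k^2}m_{kn}(H_0,U_0)\le fq^{k^2}m_{kn}(\Sigma,U_0)\le fq^{11k^2n^2}$$
by Lemma \ref{lem:witt}. Together with \eqref{eq:subring} this proves \eqref{eq:linear}.
\end{proof}

\section{Simple factors and a proof of Theorems \ref{thm:main1} and \ref{thm:main2}}\label{sec:simple}
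\subsection{Normal products of simple groups}\label{subsec:setting}
We fix the following setting for this subsection. The group $G$ has a closed normal subgroup $N=S_1\times\cdots\times S_k$, whose factors it permutes transitively. Each $S_i$ is isomorphic to a group $S$, which is either a finite non-abelian simple group or a compact connected simple Lie group with trivial centre. We are given a $G$-algebra $C=\End(W)$ on which $N$ acts faithfully, and $m_2(C)\le M$.

Let $\widetilde S$ be the universal covering group of $S$, and put $\widetilde N=\prod_i\widetilde S_i$. The action of $N$ lifts uniquely to a representation $\rho$ of $\widetilde N$ on $W$. The group $G$ acts on $\widetilde N$, and by uniqueness $\rho:\widetilde N\to C$ is equivariant.

We first bound the field of definition. Using subgroups to locate constituents of $W\ot W^*$ is a method found in \cite{MMT} and \cite{GT}. Here we use it to count principal series.

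\begin{lemma}\label{lem:field}
If $S$ is a finite group of Lie type over $\FF_q$, then $q\le L$.
\end{lemma}
\begin{proof}
We may discard finitely many groups, so that $\widetilde S$ is the group of fixed points of a Steinberg endomorphism of a simply connected algebraic group. Let $P=T\ltimes P_u$ be a Borel subgroup of $\widetilde S=\widetilde S_1$. Let $C_1\subseteq C$ be the span of $\rho(\widetilde S_1)$. The factors $S_i$ with $i>1$ act trivially on $C_1$. Since $\ell(C)\le M$, Clifford's theorem shows that the irreducible $S$-constituents of $C_1$ lie in at most $M$ orbits of $\Aut(S)$.

Suppose first that $S$ is not a Suzuki or Ree group. The highest root $\alpha$ is then defined over $\FF_q$. Its root subgroup $R$ is central in $P_u$, and is a one dimensional $\FF_q$-space on which $T$ acts through $\alpha:T\to\FF_q^\times$. Some non-trivial character $\psi$ of $R$ occurs in $W$. The projection onto its eigenspace lies in $C_1$ and is fixed by $P_u$. Its $T$-conjugates are orthogonal projections, and they span the regular representation of $T/\ker\alpha$. By Frobenius reciprocity, $C_1$ has a constituent in common with
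$$I_\lambda=\Ind_P^{\widetilde S}(\lambda\circ\alpha)$$
for each of the $q-1$ characters $\lambda$ of $\FF_q^\times$.

Suppose that $I_\lambda$ and $I_\mu$ have a common constituent. By Mackey's formula and the Bruhat decomposition, $\lambda\circ\alpha=\mu\circ w\alpha$ for some $w$ in the Weyl group of $\widetilde S$. Composing with the coroot $\alpha^\vee:\FF_q^\times\to T$ gives $\lambda^2=\mu^j$, where $j=\langle w\alpha,\alpha^\vee\rangle\in\{0,\pm1,\pm2\}$. So an irreducible representation occurs in $I_\lambda$ for at most $10$ values of $\lambda$. Inner and diagonal automorphisms preserve the isomorphism class of every $I_\lambda$, and they form a normal subgroup of $\Aut(S)$ of index at most $6\log_2q$. It follows that
$$q-1\le60M\log_2q.$$

For a Suzuki or Ree group we take $R=Z(P_u)$. It has order $q$, and $T$ permutes its non-trivial characters transitively. The same argument gives $q-1$ distinct characters of $T$ whose induced representations meet $C_1$. The Weyl group has order at most $16$ and $|\Out(S)|\le\log_2q$, so the same inequality holds.
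\end{proof}

It follows that $|\Out(S)|\le L$ in all cases. By the classification of finite simple groups, $S$ is of one of the four kinds below. In each case we define a representation $Y$ of $\Aut(S)$ and an integer $r\ge1$. If $S$ is finite, $Y$ is the span in $\CC[\widetilde S]$ of a generating set $\Delta\ni1$ that is stable under $\Aut(S)$.

\smallskip
(i) \emph{$S$ is connected.} Put $Y=\CC\oplus\mathrm{Lie}(S)_\CC$ and $r=1$. If $S$ is classical, with natural representation $\CC^e$, then $Y\subseteq\End(\CC^e)$ and $m_n(S,Y)\le(2n)^{2n}$. This is trivial if $e\le2n$. If $e>2n$, the invariants are spanned by perfect matchings, by the first fundamental theorem. If $S$ is exceptional then $m_n(S,Y)\le249^n$.

(ii) \emph{$S=\Alt_e$ with $e\ge9$.} Let $\Delta$ consist of $1$ and the lifts of order three of the $3$-cycles, and put $r=1$. The set $\Delta$ is an equivariant image of $\{1,\ldots,e\}^3$, so $m_n(S,Y)\le2(3n)^{3n}$.

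(iii) \emph{$S$ is the simple quotient of a classical group on $U=\FF_Q^e$, with $e\ge9$.} Here $Q\le L$. Let $p$ be the characteristic. The centre of $\widetilde S$ has order prime to $p$. Let $\Delta$ be the set of $p$-elements $g\in\widetilde S$ for which $g-1$ has rank at most two on $U$, and put $r=\lceil e/4\rceil$. The set $\Delta$ is an equivariant image of a stable subset of $(U\times U^*)^2$. So $|\Delta|\le Q^{4e}$, and by Lemma \ref{lem:witt}
$$m_n(S,Y)\le\min\{Q^{16rn},Q^{40n^2}\}.$$
The space $U$ has a totally singular subspace of dimension $r+1$ (any subspace, in the linear case). Its special linear group lies in a Levi subgroup, and its transvections have $\rk(g-1)\le2$ on $U$. Taking the transvections with a fixed axis, we see that $\Delta$ contains a subgroup isomorphic to $\FF_p^r$.

(iv) \emph{$S$ is any other finite simple group.} Apart from finitely many groups, $S$ is of Lie type and of bounded rank. So $|\widetilde S|\le L$ by Lemma \ref{lem:field}. Put $\Delta=\widetilde S$ and $r=1$.

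\smallskip
In all four cases we have
\begin{equation}\label{eq:Y}
m_n(S,Y)\le\Psi_r(Ln).
\end{equation}

\begin{lemma}\label{lem:simple}
Let $W'=W_1\ot\cdots\ot W_k$ be an irreducible constituent of $\rho$.
\begin{enumerate}
\item At most $M$ of the $W_i$ are non-trivial, and each $\End(W_i)$ is a quotient of $Y^{\ot M}$.
\item $m_n(N,\End(W'))\le\Psi_r(Ln)$.
\item If $k\le2M$, then $\gamma_r(n)\le m_{Ln}(G,C)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Y_i\subseteq C$ be the image of the $i$-th copy of $Y$ under $\rho$ or its derivative. The subspace $\sum_iY_i$ is $G$-stable, contains $1$, and generates the span of $\rho(\widetilde N)$. By Lemma \ref{lem:generation}, $\End(W')$ is spanned by products of $M$ operators, each of which acts on a single tensor factor by an element of $Y$. If more than $M$ factors were non-trivial, a tensor product of non-zero traceless operators on these factors would be orthogonal to all such products. This proves the first claim in (1). The second follows by taking the partial trace over the other factors.

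By (1), $m_n(N,\End(W'))=\prod_im_n(S,\End(W_i))\le m_{Mn}(S,Y)^M$. So (2) follows from \eqref{eq:Y} and \eqref{eq:psi}.

If $r=1$ then (3) is Lemma \ref{lem:basic}(1), so assume that we are in case (iii). Let $\Delta_N\subseteq\widetilde N$ be the union of the $k$ copies of $\Delta$. Its elements are $p$-elements, so they have distinct images in $N$, and $\rho$ embeds $\Delta_N$ in $C$. The restrictions of the affine functions on $C$ separate points, and therefore generate the $G$-algebra $\CC^{\Delta_N}$. This algebra has length at most $k^2m_2(S,\Delta)\le L$. By Lemma \ref{lem:generation} it is a quotient of $(\CC\oplus C)^{\ot L}$. Since $\CC\oplus C$ embeds in $C\ot C$, Lemma \ref{lem:lower} gives $\gamma_r(n)\le m_{2n}(G,\Delta_N)\le m_{4Ln}(G,C)$.
\end{proof}

\subsection{Basic algebras}
\begin{proposition}\label{prop:basicalg}
Let $B$ be a basic $G$-algebra with $m_4(B)\le M$. Then there is an $r\ge1$ such that $\gamma_r(n)\le m_{Ln}(B)$ and $m_n(B)\le\Psi_r(Ln)$ for all $n$.
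\end{proposition}
\begin{proof}
We may assume that $G$ acts faithfully.

\emph{Case 1: $B=\End(W)$.} The group $G$ is non-trivial. It has a non-trivial closed normal subgroup $N$ which is either finite elementary abelian or as in Subsection \ref{subsec:setting}. Indeed, if there is a non-trivial closed abelian normal subgroup, we take its elements of order dividing a suitable prime. Otherwise $G^0$ has trivial centre. We then take the product of an orbit of simple factors of $G^0$, or a minimal normal subgroup if $G^0=1$. The subalgebra $B^N$ is stable and proper, so $B^N=\CC$.

Suppose that $N$ is abelian, and let $B=\bigoplus_{u\in U}B_u$ be the decomposition into non-zero eigenspaces. If $0\ne b\in B_u$ then $b^*B_u\subseteq B^N=\CC$. So $B_u$ is a line spanned by a unitary, and $U$ is a subgroup of the dual of $N$. Stable subgroups of $U$ give stable subalgebras, so $G$ is irreducible on $U$. The space $(B^{\ot(n+1)})^N$ is the sum of the lines $B_{u_0}\ot\cdots\ot B_{u_n}$ with $\sum u_i=0$. Multiplication identifies each of these lines with $\CC$, compatibly with $G$. We obtain the known formula (compare \cite{GT})
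\begin{equation}\label{eq:weil}
m_{n+1}(B)=m_n(G,U).
\end{equation}
Proposition \ref{prop:linear} now gives both inequalities.

If $N$ is not abelian, we apply Lemma \ref{lem:simple} with $C=B$ and $W'=W$. Every $W_i$ is non-trivial because $N$ is faithful, so $k\le M$. Parts (2) and (3) give the two inequalities.

\emph{Case 2: $B=\CC^X$.} Here $G$ is a finite primitive permutation group. Let $N$ be a minimal normal subgroup; it is transitive. By \cite[Theorem 4.3B]{DM} there are two possibilities. In the first, $N$ is elementary abelian and regular. Then $G_x$ is irreducible on $N$ and $m_{n+1}(B)=m_n(G_x,N)$, so Proposition \ref{prop:linear} applies. In the second, $N=S_1\times\cdots\times S_k$ is non-abelian. The socle $N^+$ is then either $N$ or the product of $N$ with a second, isomorphic, minimal normal subgroup, and it has trivial centralizer.

In the second possibility take $W=\CC^X$ and $C=\End(W)$. Then $m_n(C)=m_{2n}(B)$, and we are in the setting of Subsection \ref{subsec:setting}. We claim that $k\le2M$. By Lemma \ref{lem:simple}(1) it is enough to find an irreducible representation of $N$ which has an $N_x$-fixed vector and is non-trivial on at least half of the factors.

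Since $G=NG_x$, the projections $R_i$ of $N_x$ to the $S_i$ are either all proper or all onto. If they are proper, we take the tensor product of non-trivial constituents of the representations $\CC^{S_i/R_i}$. If they are onto, then by Scott's lemma \cite{Sc} $N_x$ is a product of full diagonal subgroups over the blocks of a partition of the factors. No block is a singleton, since otherwise all blocks would be and $N_x=N$. We pair off the factors in each block, leaving at most one unpaired, and put a non-trivial irreducible representation and its dual on each pair. This proves the claim.

The lower bound now follows from Lemma \ref{lem:simple}(3). For the upper bound, we have $[G:N^+]\le(|\Out(S)|^kk!)^2\le2^L$. The length of $W$ as a representation of $N^+$ is thus at most $m_2(N^+,X)\le2^LM$. Each irreducible constituent $W'$ is a tensor product of one or two representations to which Lemma \ref{lem:simple}(2) applies. Minkowski's inequality in $L^{2n}(N^+)$ and \eqref{eq:psi} give
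$$m_n(G,X)\le m_{2n}(N^+,X)\le(2^LM)^{2n}\max_{W'}m_n(N^+,\End(W'))\le\Psi_r(Ln).\qedhere$$
\end{proof}

\subsection{Proof of Theorems \ref{thm:main1} and \ref{thm:main2}}
Let $d=\dim A\ge2$, so that $M=m_4(A)\ge2$. Apply Proposition \ref{prop:basicalg} to the algebras $B_j$ of Proposition \ref{prop:reduction}. Let $r$ be the largest of the resulting integers, or $r=1$ if there are none. Using \eqref{eq:psi} we obtain
$$\gamma_r(n)\le m_{Ln}(A),\qquad m_n(A)\le\Psi_r(Ln).$$
If $Ln\le d$ then $\Psi_r(Ln)=\Phi(Ln)$. If $Ln>d$ then $m_n(A)\le d^n\le\Phi(Ln)$. This proves the upper bound in Theorem \ref{thm:main2}.

For the lower bound put $j=\min(n,d)$. The permutations of the factors of $A^{\ot j}$ are linearly independent, so $m_{2j}(A)\ge j!\ge j^{j/2}$. As $4j\lceil n/j\rceil\le8n$, Lemma \ref{lem:basic}(1) gives $m_{8n}(A)\ge j^n$. This completes the proof of Theorem \ref{thm:main2}. Theorem \ref{thm:main1} follows because $\Phi(Ln)\le2^{L^2n^2}$; the case $d=1$ is trivial. \qed

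\section{Standard representations and a proof of Theorem \ref{thm:main3}}\label{sec:standard}
Conditions (1) and (2) of Theorem \ref{thm:main3} are equivalent by Theorem \ref{thm:main1}.

We show that (3) implies (1). For an atom $W$, the number $m_n(\End(W))$ is bounded in terms of $n$ and the complexity. This is clear in case (a), and follows from the first fundamental theorem in case (b). In case (c), $\End(\omega)$ is a monomial representation on lines indexed by $U$. So $m_n(\End(W))\le m_n(U)$, and Theorem \ref{thm:main1} applies to $\CC^U$. It also bounds $m_n(X)$. Lemma \ref{lem:basic}(2), Lemma \ref{lem:tree} with $s=1$, and Lemma \ref{lem:diagonal} then bound the moments of a standard representation, and hence those of its summands.

It remains to prove that (2) implies (3). Fix $M$. In this section \emph{bounded} means bounded in terms of $M$. Definition \ref{def:standard} makes sense for projective representations. We call a projective representation \emph{admissible} if it is a summand of a standard one of bounded complexity. If a non-zero summand of a projective representation is linear, then the linear structure extends uniquely to the whole representation. So nothing is lost by working projectively.

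\begin{lemma}\label{lem:closure}
Admissibility is preserved by direct sums and tensor products with a bounded number of terms, and by induction from $H$ to $G$ when $m_4(G,G/H)$ is bounded.
\end{lemma}
\begin{proof}
The same operations on standard representations have index sets $X\sqcup X'$, $X\times X'$ and $G\times_HX$. These have bounded $m_4$, by Theorem \ref{thm:main1} and Lemmas \ref{lem:basic}(2) and \ref{lem:tree}. For tensor products we must also check that an atom of $G_x$ remains an atom of bounded complexity for $G_x\cap G_{x'}$. This is clear for atoms of kinds (a) and (b). For kind (c) it follows from the last inequality in Lemma \ref{lem:basic}(3), since $m_8(U)$ and $m_2(G_x,X')\le m_3(G,X\sqcup X')$ are bounded.
\end{proof}

We use two known results on representations of small degree. In both, $j$ depends only on $a$, and $e$ is large in terms of $a$.
\begin{enumerate}
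\item[(R1)] An irreducible representation of the double cover of $\Alt_e$ of degree at most $e^a$ factors through $\Alt_e$, and occurs in the permutation representation on $\{1,\ldots,e\}^j$. The faithful representations have exponentially large degree \cite{Sch}, and the rest is \cite[Theorem 5]{Ja}.
\item[(R2)] An irreducible representation of degree at most $Q^{ae}$ of a classical group on $U=\FF_Q^e$ occurs in a tensor product of at most $j$ representations from the following list: the permutation representation $\CC^U$; the Weil representations of $\Sp(U)$, for $Q$ odd; and the restriction of the Weil representation of the unitary group of $U$ or of $U\ot\FF_{Q^2}$. See \cite[Theorem 1.2]{GLT1} and \cite[Theorems 3.5--3.7]{GLT2}.
\end{enumerate}
The representations listed in (R2) extend irreducible representations of Heisenberg groups \cite{Ge}. They are Weil representations in our sense, with phase space $U\oplus U^*$, $U$ or $U\oplus U$.

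\begin{lemma}\label{lem:small}
Let $S$ and $Y$ be as in (i)--(iv) of Subsection \ref{subsec:setting}, with $Q$ bounded in case (iii) and $|\widetilde S|$ bounded in case (iv). Let $W$ be an irreducible representation of $\widetilde S$ such that $\End(W)$ is a quotient of $Y^{\ot M}$. Then $W$ is an admissible projective representation of $S$.
\end{lemma}
\begin{proof}
If $\dim Y$ is bounded then $W$ is an atom of kind (a). So we may assume that $S$ is alternating or classical, and that $e$ is large.

In case (i) let $\lambda$ be the highest weight of $W$. Then $\lambda-w_0\lambda$ is a weight of $\End(W)$, and hence a sum of at most $M$ roots. In the standard coordinates its $\ell^1$-norm is at most $2M$. In type $A$ we normalize $\lambda$ so that a middle coordinate vanishes, and get $\sum|\lambda_i|\le M$. In the other types all coordinates of $\lambda-w_0\lambda$, except possibly the last, equal $2\lambda_i$. For large rank this forces $\lambda$ to be a partition of size at most $M$. So $W$ occurs in a tensor product of at most $M$ copies of $\CC^e$ and its dual. These are atoms of kind (b).

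In case (ii) we have $\dim W\le e^{3M}$, and (R1) applies.

In case (iii) we have $\dim W\le Q^{4eM}$. We first exclude the possibility that $Q$ is odd, $\widetilde S=\Spin_e(Q)$, and the generator $z$ of the kernel of $\Spin_e(Q)\to\Omega_e(Q)$ acts as $-1$. The argument follows the inductions in \cite[Section 3]{GLT2}. The stabilizer of a totally singular plane has as unipotent radical a Heisenberg group of order $Q^{1+2(e-4)}$. It is normalized by a subgroup $\Spin_{e-4}(Q)$, which contains $z$ and centralizes its centre. Some non-trivial character of this centre occurs in $W$, and its eigenspace has the form $\omega\ot W'$. Here $\dim\omega=Q^{e-4}$, and $\Spin_{e-4}(Q)$ acts on $\omega$ through a Weil representation, in which $z$ is trivial. So $W'$ is a non-zero representation of $\Spin_{e-4}(Q)$ on which $z=-1$. By induction $\dim W\ge Q^{e^2/8-O(e)}$, a contradiction for large $e$.

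Thus $W$ is a representation of the classical group on $U$. By (R2) it occurs in a tensor product of boundedly many irreducible summands of Weil representations. Each of these summands is a projective representation of $S$. By Lemma \ref{lem:witt} it is an atom of kind (c) of bounded complexity.
\end{proof}

Now let $\dim\End_G(V^{\ot4})\le M$. Proposition \ref{prop:reduction}(1) writes $V$ as a sum of at most $M$ induced representations $\Ind_{G_x}^G(\epsilon_xV)$, with $m_4(G/G_x)\le M$. Each $\epsilon_xV$ is a tensor product of at most $M$ projective representations $W$ for which $\End(W)$ is basic and has $m_4\le M$. By Lemma \ref{lem:closure} it is enough to show that such a $W$ is admissible.

Let $H$ be the image of $G_x$ in $\mathrm{PU}(W)$, and choose a normal subgroup $N$ as in Case 1 of Proposition \ref{prop:basicalg}. If $N$ is abelian then $W$ is a Weil representation. By \eqref{eq:weil} we have $m_4(U)=m_5(\End(W))$, which is bounded, so $W$ is an atom of kind (c).

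Otherwise $W=W_1\ot\cdots\ot W_k$ is irreducible for $\widetilde N$, with $k\le M$. By Lemmas \ref{lem:field}, \ref{lem:simple}(1), \ref{lem:small} and \ref{lem:closure}, it is admissible for $N$. If $h\in H$ centralizes $N$, then taking commutators with a lift of $h$ gives a linear character of the perfect group $\widetilde N$. This character is trivial, and $h=1$ by Schur's lemma. So $[H:N]\le|\Out(S)|^kk!$ is bounded. Since $W$ is a summand of $\Ind_N^HW$, it is admissible for $H$. \qed

\section{Interpolations}\label{sec:interpolations}
\subsection{Proof of Theorem \ref{thm:main4}}
We use two results of Meir. First, if $\chi$ is classical, then there is a representation $Z$ of a reductive group $G$ with $\cC_\chi\cong\Rep(G)$ and $\rk^{a,b}(\chi)=\dim\Hom_G(Z^{\ot b},Z^{\ot a})$ \cite[Proposition 5.2]{Me}. Second, suppose that a one-parameter family has an infinite set of good members on which every $\rk^{a,b}$ is bounded. Then all but countably many of its members are good \cite[Proposition 7.7]{Me}.

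The minors of the pairing on $Con^{a,b}\ot Con^{b,a}$ are polynomials in $t$. So a bound on $\rk^{a,b}(\chi_t)$ that holds for infinitely many $t$ holds for all $t$.

Suppose that $\rk^{4,4}\le M$ on an infinite set of classical members. On this set, Theorem \ref{thm:main1} and the Cauchy--Schwarz inequality give
$$\rk^{a,b}\le(\rk^{a,a}\rk^{b,b})^{1/2}\le2^{M^c(a^2+b^2)/2}.$$
This bound then holds for all $t$, and all but countably many $\chi_t$ are good. Conversely, if uncountably many $\chi_t$ are good, then $\rk^{4,4}(\chi_t)$ takes some finite value infinitely often. It is therefore bounded on the whole family. \qed

By the last part of \cite[Proposition 7.7]{Me}, the same single bound makes every member of an additive family good, and every member with $t\ne0$ of a multiplicative family.

\subsection{Proof of Theorem \ref{thm:main5}}
Let $X_i\neq0$ be a finite dimensional representation of $\Gamma_i$, and let $X_i^{ss}$ be its semisimplification. The Zariski closure of the image of $\Gamma_i$ in $\GL(X_i^{ss})$ is reductive, and we let it act on $A_i=\End(X_i^{ss})$. Replacing $X_i$ by $X_i^{ss}$ does not change the composition factors of tensor products. A semisimple representation of length $\ell$ has an endomorphism algebra of dimension between $\ell$ and $\ell^2$. Hence
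\begin{equation}\label{eq:length}
m_{a+b}(A_i)^{1/2}\le\ell\bigl(X_i^{\ot a}\ot(X_i^*)^{\ot b}\bigr)\le m_{a+b}(A_i).
\end{equation}
The length of an object of the ultraproduct is the limit of the lengths of its components along the ultrafilter.

If $V^{\ot4}$ has finite length, then \eqref{eq:length} and Theorem \ref{thm:main1} show that every $V^{\ot a}\ot(V^*)^{\ot b}$ has finite length. So all objects of $\cC$ have finite length. The hom-spaces are finite dimensional because $\dim\Hom(X_i,X_i')\le\ell(X_i)\ell(X_i')$. The converse is trivial.

Now let $\cC$ be pre-Tannakian, and let $X=(X_i)$ be neither zero nor invertible. For almost all $i$ we have $\dim A_i\ge2$, and $m_4(A_i)$ is bounded. Theorem \ref{thm:main2} gives numbers $d_i,r_i$ and a common value of $L$. Let $d,r\in\{1,2,\ldots,\infty\}$ be the limits, and let $\Phi$ be the corresponding function. For $n\ge L$ we get
$$\Phi(\lfloor n/L\rfloor)^{1/2}\le\ell(X^{\ot n})\le\Phi(Ln).$$
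The order of magnitude of $\log\Phi(n)$ is $n^2$ if $r=\infty$. It is $n\log n$ if $r<\infty$ and $d=\infty$, and it is $n$ if both are finite. \qed

\section{Examples}\label{sec:examples}
\subsection{The projective line, and the number four}
Let $X=\mathbb P^1(\FF_p)$, and let $G=\mathrm U(1)^X\rtimes\mathrm{PGL}_2(p)$ act on $V=\CC^X$ by monomial matrices. The endomorphisms of $V^{\ot3}$ that commute with the torus are spanned by the matrix units $E_{x,y}$, where $x\in X^3$ and $y$ is a rearrangement of $x$. Since $\mathrm{PGL}_2(p)$ is $3$-transitive, we get
$$\dim\End_G(V^{\ot3})=1+3\cdot3+6=16$$
for every $p$. On the other hand $\CC^X\subseteq\End(V)$, and the cross-ratio shows that $\dim\End_G(V^{\ot4})\ge m_4(X)\ge p-2$. So $4$ cannot be replaced by $3$ in Theorems \ref{thm:main1}, \ref{thm:main3} and \ref{thm:main5}.

\subsection{Wreath products, and the shape of the bound}
Let $G=\GL_e(\FF_2)^k\rtimes\Sym_k$ act on $X=(\FF_2^e)^k$, and let $g_n$ be the number of subspaces of $\FF_2^n$. If $e\ge n$, the group $\GL_e(\FF_2)$ has $g_n$ orbits on $n$-tuples of vectors. An orbit of $G$ on $X^n$ is a multiset of $k$ such orbits, so
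$$m_n(X)=\binom{g_n+k-1}{k}.$$
We have $g_4=67$ and $g_{2n}\ge2^{n^2}$. Therefore
$$M=m_4(X)\le(k+1)^{67},\qquad m_{2n}(X)\ge2^{kn^2}/k!\quad\text{for }e\ge2n .$$
In any bound of the form $m_n\le2^{f(M)n^2}$, with $f$ non-decreasing, the function $f$ must thus grow at least like a positive power of $M$. The factor $n^2$ cannot be replaced by a function of smaller order either. The same conclusions hold for matrix algebras, since $m_n(\End(\CC^X))=m_{2n}(X)$.

\end{document}
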